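\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{A special Lagrangian for every stable Lagrangian surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of the Thomas--Yau existence conjecture in complex dimension two. An almost calibrated Lagrangian surface in a Calabi--Yau surface can be deformed, by Hamiltonian isotopies and Lagrangian disk surgeries, until it either decomposes or converges to a special Lagrangian. In particular, stable Lagrangian spheres in K3 surfaces are Hamiltonian isotopic to special Lagrangians. The proof is a continuity method for almost complex structures all of whose curves are Lagrangian. It also gives the nearby Lagrangian conjecture for almost calibrated Lagrangians over closed oriented surfaces of genus at least two.
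\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This article constructs special Lagrangian representatives for almost calibrated Lagrangian surfaces, with no assumption on their genus, symmetry or curvature. Such a surface is a pseudoholomorphic curve for an almost complex structure whose curves are all Lagrangian. We deform that structure and follow the curve. The maximum principle allows the curve to move without flux, the calibration bounds its area, and the adjunction formula keeps it embedded. Unless the curve decomposes, the only accident along a generic deformation is a single node, and crossing a node is at most a Lagrangian disk surgery.\\

{\bf Scientific context}. Lagrangian disk surgery \cite{Po,Ya} is the geometric counterpart of cluster mutation. Casals and Gao \cite{CG} proved that it can be iterated indefinitely on fillings of positive braid closures, so that it reaches every cluster seed. They conjecture that the resulting classification is complete. As they explain, the heart of that conjecture is a generalization of the nearby Lagrangian conjecture: Hamiltonian isotopies and disk surgeries should produce all the Lagrangians in a given situation from a standard one. Published and announced uniqueness theorems of this kind, such as \cite{EP,Hi,DGI,Ts,GWY}, rely on foliations by rational curves. These foliations are absent from K3 surfaces and abelian surfaces, and from any compactification of the cotangent bundle of an oriented surface of higher genus.

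In a Calabi--Yau manifold the standard Lagrangians are the special ones. Thomas \cite{Th} and Thomas and Yau \cite{TY} conjectured that a stable Lagrangian is Hamiltonian isotopic to a special Lagrangian, to be found by mean curvature flow. That flow can develop singularities \cite{Ne}, and Joyce \cite{Jo} reformulated the conjecture as a flow with surgeries. In complex dimension two, Lotay and Oliveira \cite{LO} established the circle-invariant case in Gibbons--Hawking spaces, and Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} continued the flow through certain neck pinches. Variational approaches are developed in \cite{SW,Wo,Li}, and Li \cite{Li} also proposes a continuity method in place of the flow. To our knowledge, these approaches do not yield a special Lagrangian in the Hamiltonian isotopy class of a general stable Lagrangian, even for spheres in K3 surfaces.\\

{\bf The Question}. A \emph{Calabi--Yau surface} $(X,\omega,\Omega)$ is a compact complex surface with a K\"ahler form $\omega$ and a nowhere vanishing holomorphic $2$-form $\Omega$. The metric need not be Ricci-flat. On an oriented Lagrangian $L$, the form $\Omega$ is a positive area form multiplied by $e^{i\theta}$, and $\theta$ is called the \emph{phase}. A \emph{window} is an open interval $\W\subset\R$ of length at most $\pi$. The Lagrangian is \emph{almost calibrated} if its phase takes values in a window, and \emph{special} if its phase is constant. We ask whether an almost calibrated $L$ can be turned into a special Lagrangian by Hamiltonian isotopies and disk surgeries.

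Stability excludes the possibility that $L$ falls apart. A \emph{decomposable cycle} in $\W$ is a current $\sum m_iC_i$, where the $C_i$ are closed connected branched immersed Lagrangians with phase in $\W$, the $m_i$ are positive integers, and $\sum m_i\geq2$. A disk surgery is \emph{non-separating} if the boundary of the disk does not separate the surface. Section \ref{sec:nodes} recalls the definition of the surgery.

\begin{definition}\label{def:stable}
Let $L$ have phase in $\W$. Consider the embedded Lagrangians with phase in $\W$ that are obtained from $L$ by Hamiltonian isotopies and non-separating disk surgeries. We call $L$ \emph{stable} in $\W$ if no sequence of them converges to a decomposable cycle in $\W$.

We call $L$ \emph{numerically stable} in $\W$ if its class is not a sum of two or more classes $A\in H_2(X;\Z)$ satisfying
\[
\textstyle\int_A\omega=0,\qquad A\cdot A\geq-2,\qquad \int_A\Omega\in\R_{>0}\cdot e^{i\W}.
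\]
\end{definition}

{\bf The Main Result}. We prove that decomposition is the only obstruction.

\begin{thm}\label{thm:main}
Let $(X,\omega,\Omega)$ be a Calabi--Yau surface and $L\subset X$ a closed connected embedded Lagrangian with phase in a window $\W$. Then there are $T\in(0,1]$ and a continuous family $(L_t)_{t\in[0,T)}$ of Lagrangians with phase in $\W$, starting at $L_0=L$, with the following properties.
\begin{itemize}
\item[(i)] Outside a closed discrete subset of $[0,T)$, the $L_t$ are embedded and move by Hamiltonian isotopy. At each exceptional time, $L_t$ has a single transverse double point. The Hamiltonian isotopy classes just before and just after that time agree, or differ by a non-separating disk surgery.

\item[(ii)] For some sequence $t_n\to T$, the surfaces $L_{t_n}$ converge either to a decomposable cycle in $\W$, or to an irreducible special Lagrangian with multiplicity one. The second alternative holds if $L$ is stable or numerically stable.

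\item[(iii)] In the second alternative, if the special Lagrangian is embedded, then the family extends smoothly to it at $t=T$, and only finitely many surgeries occur. It is always embedded if $L$ is a sphere. For arbitrary $L$, it is embedded provided that we first replace $\omega$ by $\omega+dd^c\varphi$, for a suitable arbitrarily $C^\infty$-small function $\varphi$, and $L$ by its image under the Moser isotopy.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:main}
Let $L$ be a closed connected embedded almost calibrated Lagrangian in a Calabi--Yau surface.
\begin{itemize}
\item[(i)] If $L$ is a stable or numerically stable sphere, then it is Hamiltonian isotopic to a special Lagrangian.

\item[(ii)] Suppose that $L$ is numerically stable. This is automatic if $[L]$ generates the kernel of $\omega:H_2(X;\Z)\to\R$. Then, after an arbitrarily small change of K\"ahler potential, $L$ is obtained from an embedded special Lagrangian by finitely many Hamiltonian isotopies and disk surgeries. No surgery is needed if every class in $H_2(X,L;\Z)$ with nonzero boundary has nonzero symplectic area.
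\end{itemize}
\end{cor}

The next two consequences carry no stability hypothesis.

\begin{cor}\label{cor:free}
\begin{itemize}
\item[(i)] In a flat Calabi--Yau $4$-torus, every embedded almost calibrated Lagrangian torus is Hamiltonian isotopic to an affine subtorus.
\item[(ii)] In a K3 surface, any two homologous embedded almost calibrated Lagrangian spheres are smoothly isotopic.
\end{itemize}
\end{cor}

{\bf Nearby Lagrangians}. The nearby Lagrangian conjecture holds for the sphere, the projective plane, the torus and the Klein bottle \cite{Hi,DGI,GWY}, and a counterexample in high dimensions has been announced \cite{OA}. For oriented surfaces of higher genus we obtain it in the almost calibrated case. Let $\Sigma$ be a closed Riemann surface of genus at least two, with canonical bundle $K=T^*\Sigma$. Let $\varpi$ be the holomorphic symplectic form of $K$, normalized so that $\re\varpi$ is the standard symplectic form.

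\begin{thm}\label{thm:nearby}
Let $\kappa$ be any K\"ahler form on the ruled surface $\mathbb{P}(K\oplus\C)\supset T^*\Sigma$, and let $s\in\R$. If $L\subset T^*\Sigma$ is a closed connected exact Lagrangian on which $\kappa+s\im\varpi$ is nowhere zero, then $L$ is Hamiltonian isotopic to the zero section.
\end{thm}

\begin{remark}\label{rmk:scope}
The stability condition in \cite[Section 7]{TY} forbids presentations of $L$ as a connected sum whose summands have average phases within the range of $\theta$. Definition \ref{def:stable} differs in that it allows arbitrary limits and prior surgeries, and asks for pointwise phases in $\W$. We do not claim that the two conditions are equivalent. We prove nothing about the mean curvature flow, and no converse to Theorem \ref{thm:main}. The almost calibrated hypothesis provides our area bound, and we have not been able to remove it. In particular, we do not prove the full nearby Lagrangian conjecture for $\Sigma$.\hfill$\Box$
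\end{remark}

Several ingredients have precedents. Following a curve along a path of almost complex structures is Gromov's method \cite{Gr}, and it is the basis of work on the symplectic isotopy problem such as \cite{ST}. Proposition \ref{prop:deform} is a variant of McLean's theorem \cite{Mc}, with a free phase parameter as in Salur's extension \cite{Sa}. Definite triples of $2$-forms are taken from Donaldson \cite{Do}. The auxiliary parameter in Section \ref{sec:generic} is in the spirit of Lee's family invariants \cite{Le}.\\

{\bf Notation}. The genus of $L$ is $g$. A holomorphic map is \emph{simple} if its domain is a smooth closed connected Riemann surface and it is somewhere injective. We often use the same letter for such a map and its image. We use without comment that a smooth isotopy of closed embedded Lagrangians with zero flux extends to a Hamiltonian isotopy.\\

{\bf Structure of the manuscript}.
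\begin{itemize}
\item[(i)] Section \ref{sec:phase} sets up the prescribed phase equation and proves its openness and compactness properties.
\item[(ii)] Section \ref{sec:nodes} identifies the exact solutions near a nodal curve with its two resolutions.
\item[(iii)] Section \ref{sec:generic} shows that singular solutions are rare along a generic path.
\item[(iv)] Section \ref{sec:proof} continues the solution through nodes and proves Theorem \ref{thm:main} and its corollaries. It ends with the proof of Theorem \ref{thm:nearby}.
\end{itemize}

\section{Lagrangians with prescribed phase}\label{sec:phase}

Let $\omega$, $\re\Omega$ and $\im\Omega$ be closed $2$-forms on a $4$-manifold $X$. They form a \emph{definite triple} if, at each point, they span a $3$-dimensional space on which the wedge product is positive definite. Calabi--Yau surfaces are examples. The K\"ahler condition itself is used only in Lemma \ref{lem:endpoint} and in the statements about K\"ahler potentials that depend on it.

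\subsection{The almost complex structures $I_\vartheta$}
Fix a metric for which the triple spans the self-dual forms. An oriented $2$-plane $P$ is a complex line for exactly one orthogonal complex structure inducing the orientation of $X$. Its fundamental form is a positive multiple of the self-dual part of $P$. Evaluating a self-dual form on $P$ amounts to taking the inner product with that self-dual part. Hence orthogonal complex structures correspond bijectively to the rays spanned by $(\omega(P),\Omega(P))\in\R\times\C$.

\begin{definition}
For a function $\vartheta:X\to\R$ and $\tau\in\R$, let $I_{\vartheta,\tau}$ be the orthogonal almost complex structure whose complex lines satisfy $(\omega(P),\Omega(P))\in\R_{>0}\cdot(\tau,e^{i\vartheta})$. We write $I_\vartheta=I_{\vartheta,0}$.
\end{definition}

Thus $I_\vartheta$-holomorphic curves are exactly the branched immersed Lagrangians whose phase is the restriction of $\vartheta$. The form $\omega$ is the real part of a nowhere vanishing $(2,0)$-form for $I_\vartheta$, and so $c_1=0$.

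We use positivity of intersections and the adjunction formula \cite[Appendix E]{MS}. For a simple curve $C$ of genus $g'$, the latter reads
\begin{equation}\label{eq:adj}
[C]\cdot[C]=2g'-2+2\delta(C).
\end{equation}
Here $\delta(C)\geq0$ vanishes exactly when $C$ is embedded, and it is the number of double points when $C$ is immersed with transverse double points. In particular, $[L]\cdot[L]=2g-2$.

\subsection{Deformations}
The Lagrangian immersions near a given one $u:S\to X$ are, up to reparametrization, the graphs of small closed $1$-forms $a$ on $S$. We call $[a]\in H^1(S;\R)$ their \emph{flux}.

\begin{prop}\label{prop:deform}
Let $\vartheta_{t,c}$ be a smooth two-parameter family of functions on $X$. Let $u:S\to X$ be an $I_{\vartheta_{t_0,c_0}}$-holomorphic immersion of a closed connected surface. Suppose that $\partial_c\vartheta$ is nonnegative along $u$ and positive somewhere on it. Then the triples $(t,c,u')$ near $(t_0,c_0,u)$, with $u'$ an unparametrized $I_{\vartheta_{t,c}}$-holomorphic immersion, form a manifold on which $t$ and the flux are coordinates.
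\end{prop}

\begin{proof}
The phase is a submersion on the oriented Lagrangian Grassmannian, whose fibers are spheres of complex lines. The tangent space of the Grassmannian at $P$ consists of the symmetric bilinear forms on $P$. The tangent space of the fiber consists of the forms $Q$ with $Q(I\cdot,I\cdot)=-Q$, that is, the trace-free ones. The differential of the phase is therefore a nonzero multiple of the trace.

Write $a=a_0+df$, where $a_0$ lies in a fixed complement to the exact forms in the closed forms. The graph of $a$ is holomorphic if and only if its phase equals $\vartheta_{t,c}$. By the previous paragraph, the linearization of this equation in $(f,c)$ is
\[
(f,\dot c)\longmapsto Df-\dot c\,\partial_c\vartheta,
\]
where $D$ is a second-order elliptic operator with no term of order zero. At an element of the kernel, $Df$ has one sign. The strong maximum principle shows that $f$ is constant, and then $\dot c=0$. Since $D$ has index zero, the linearization is an isomorphism $C^{2,1/2}(S)/\R\oplus\R\to C^{0,1/2}(S)$. The implicit function theorem and elliptic regularity conclude the proof.
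\end{proof}

\begin{remark}\label{rmk:extend}
Consider a family of embedded solutions with zero flux, defined for $t<T$. If it has an embedded limit along one sequence $t_n\to T$, then it extends smoothly through $T$. Indeed, in the coordinates of Proposition \ref{prop:deform} at the limit, the family is a line of constant flux.\hfill$\Box$
\end{remark}

\subsection{Compactness}\label{ssec:compact}
Suppose now that $X$ is closed and $L$ has phase in $\W$. Choose an increasing diffeomorphism $\Phi:\R\to\W$ and a function $h_0:X\to\R$ such that $\Phi(h_0)$ restricts to the phase of $L$. We consider the paths
\[
h_t=(1-t)h_0+k_t,\qquad \vartheta_{t,c}=\Phi(h_t+c),\qquad t\in[0,1],\quad c\in\R,
\]
where $k$ is a smooth function on $[0,1]\times X$ with $k_0=k_1=0$.

A \emph{solution} at time $t$ is a number $c$ together with an $I_{\vartheta_{t,c}}$-holomorphic map in the class $[L]$. Since $\partial_c\vartheta>0$, the map determines $c$. The surface $L$ is a solution at time $0$, and solutions at time $1$ are special Lagrangians. Let $\cS$ be the space of solutions, at all times, that are stable maps of arithmetic genus $g$, with the Gromov topology.

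\begin{lemma}\label{lem:compact}
The space $\cS$ is compact and metrizable.
\end{lemma}

\begin{proof}
The number $\int_L\Omega$ has an argument $\phi\in\W$. Computing it on a solution shows that $\phi$ lies between the minimum and the maximum of $\vartheta_{t,c}$. Hence $|c|\leq|\Phi^{-1}(\phi)|+\max|h_t|$, and all the phases lie in a fixed compact subinterval of $\W$.

Let $\gamma$ be the midpoint of $\W$. On all the complex lines that occur, the closed form $\re(e^{-i\gamma}\Omega)$ is bounded below by a fixed positive multiple of the area. Thus solutions have bounded area. Gromov's compactness theorem \cite{Gr,IS}, for curves of bounded area and genus and convergent almost complex structures, now applies.
\end{proof}

An element of $\cS$ either represents a decomposable cycle in $\W$, or has exactly one nonconstant component, which is simple. In the second case we call it \emph{irreducible}. By \eqref{eq:adj}, an irreducible element with smooth domain is embedded. An irreducible element is \emph{nodal} if its domain is irreducible with a single node, and it maps that node to a transverse double point.

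\section{Nodes and Lagrangian disk surgeries}\label{sec:nodes}

\subsection{The two resolutions}
Let $C$ be an immersed $I_\vartheta$-curve with a transverse double point. There is a Darboux chart $(z_1,z_2)\in\C^2$ centered at that point in which $\omega=\re(dz_1\wedge dz_2)$, the two branches are the coordinate axes, and $I_\vartheta(0)=i$. The conics $Q_\zeta=\{z_1z_2=\zeta\}$ are Lagrangian, and the \emph{waist} $\{|z_1|=|z_2|\}$ of $Q_\zeta$ bounds a disk of area $2\pi\im\zeta$.

Suppose that this is the only singular point of $C$. Let $U$ be a neighborhood that deformation retracts to $C$, and let $\lambda$ be a primitive of $\omega$ on $U$ with integral zero on every loop in $C$. A Lagrangian in $U$ is \emph{exact near $C$} if $\lambda$ has integral zero on all its loops.

For real $s\neq0$, the conic $Q_s$ is the graph, over each punctured axis, of the differential of $\pm s\log|z_j|$. Cutting off these two functions at a fixed radius gives, for small $s$, an embedded Lagrangian $C_s$ equal to $C$ outside a fixed ball. The class of $\lambda|_{C_s}$ vanishes on the waist and tends to zero with $s$. So there is a small closed $1$-form on $C_s$, supported outside the ball, whose graph is exact near $C$. For a given sign of $s$ these choices form a connected set. They therefore define two Hamiltonian isotopy classes $C^+$ and $C^-$.

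These are the two Polterovich resolutions of $C$, with their flux normalized. Passing from one to the other is the \emph{Lagrangian disk surgery} along the disk $\{z_2=\pm\bar z_1,\ |z_1|^2\leq|s|\}$ that spans the waist \cite{Po,Ya,PT}. It is non-separating when the normalization of $C$ is connected.

\subsection{The shape of a neck}

\begin{lemma}\label{lem:neck}
Let $L_n$ be embedded solutions converging to a stable map, with a node at which two embedded branches cross transversely. In the chart above, there are $p_n\to0$ and nonzero $\zeta_n\to0$ such that the following holds. For every $\varepsilon>0$ there is $r>0$ for which, when $n$ is large, $L_n-p_n$ is $\varepsilon$-close to $Q_{\zeta_n}$ in the ball of radius $r$. Closeness is measured in $C^1$ after rescaling, at each point, by the distance to the origin. The waist of $L_n$ bounds a small disk of area $2\pi\im\zeta_n+o(|\zeta_n|)$.
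\end{lemma}

\begin{proof}
Parametrize the neck holomorphically by
\[
u_n:\{Z_1Z_2=e^{-2R_n},\ |Z_1|,|Z_2|\leq1\}\longrightarrow\C^2,
\]
with small energy, and put $\rho=|Z_1|+|Z_2|$. Derivatives are taken in cylindrical coordinates. Let $p_n$ be the mean of $u_n$ on the central circle. By exponential decay on long cylinders \cite[Lemma 4.7.3]{MS} and elliptic estimates, $u_n-p_n$ and its derivatives are $O(\rho^{3/4})$.

After linear changes of coordinates that tend to the identity, the $n$-th almost complex structure equals $i$ at $p_n$. Then $\bar\partial u_n=O(\rho^{3/2})$ in $C^1$. On the infinite cylinder, $\bar\partial$ is invertible between H\"older spaces with any exponential weight whose exponent is not an integer. Applying this separately to the two halves of the neck, we solve $\bar\partial v_n=\bar\partial u_n$ with $v_n=O(\rho^{3/2})$ in $C^1$. The Laurent expansion of the bounded holomorphic map $u_n-v_n$ gives
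\[
u_n=p_n+a_nZ_1+b_nZ_2+O(\rho^{3/2})\quad\text{in }C^1,
\]
with $a_n,b_n\in\C^2$. Convergence to the two branches shows that $a_n$ and $b_n$ have limits that are nonzero vectors in the first and second axes, respectively. Let $\zeta_n$ be $e^{-2R_n}$ times the product of the first component of $a_n$ and the second component of $b_n$. All the assertions follow from the expansion.
\end{proof}

\begin{prop}\label{prop:recognize}
Let $L_n$ be embedded solutions that converge to a nodal solution $C$ and are exact near $C$. For large $n$, the surface $L_n$ belongs to $C^+$ or to $C^-$.
\end{prop}

\begin{proof}
Applying Hamiltonian diffeomorphisms that tend to the identity and are translations near the node, we may assume that $p_n=0$. Exactness and Lemma \ref{lem:neck} give $\im\zeta_n=o(|\zeta_n|)$. Put $s_n=\re\zeta_n$. Let $\rho$ be a function on the complement of the node that is positive and equals the distance to the node near it. Then $L_n$ and $C_{s_n}$ are $o(1)$-close in $C^1$ for the metric rescaled by $\rho^{-2}$. This follows from Lemma \ref{lem:neck} near the node, and from smooth convergence elsewhere.

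After rescaling at any point, the pairs $(X,C_s)$ range over a compact family of local models. The usual construction of Weinstein neighborhoods, by the normal exponential map and Moser's argument, is local. It therefore gives fiberwise convex Weinstein neighborhoods of the $C_s$ whose size in the rescaled metric is independent of $s$. Thus $L_n$ is the graph of a closed $1$-form $a_n$ on $C_{s_n}$, whose pointwise norm in the original metric is $o(1)$.

The integral of $a_n$ on the waist is zero, and its integrals on a basis of loops of bounded length tend to zero. So $a_n$ is cohomologous to a $C^\infty$-small closed form $b_n$ supported outside the fixed ball. The graphs of $(1-r)a_n+rb_n$, for $r\in[0,1]$, are embedded and have zero flux. The last one represents $C^+$ or $C^-$.
\end{proof}

\section{Generic paths of phases}\label{sec:generic}

\subsection{Actions}
Let $\Pi_0=\omega(H_2(X;\Z))\subset\R$. The rule $\partial D\mapsto\int_D\omega$ defines a homomorphism from smooth $1$-boundaries to $\R/\Pi_0$. Since the target is divisible, we may extend it to all smooth $1$-cycles. We call the value of this extension on a loop its \emph{action}. Along a Lagrangian, the action depends only on the homology class of the loop in that Lagrangian. In a family of loops it lifts to a real function, with derivative $\oint\iota_\xi\omega$ in the direction $\xi$.

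Let $\Pi\supset\Pi_0$ be the finitely generated subgroup of $\R$ formed by the lifts of the actions of cycles in $L$. The \emph{actions} of a simple map $u:S\to X$ are those of the loops in $S$. If $u(x)=u(y)$ with $x\neq y$, the action of the image of a path from $x$ to $y$ is a \emph{gap} of $u$. It is well defined modulo the actions of $u$.

\subsection{Transversality}

\begin{lemma}\label{lem:generic}
The function $k$ in Section \ref{ssec:compact} can be chosen so that the following hold at all times $t\in(0,1)$.
\begin{itemize}
\item[(a)] For every finitely generated group $\Pi'\supset\Pi_0$, at most countably many simple solutions at time $t$ have all their actions in $\Pi'$.
\item[(b)] A simple solution with actions in $\Pi$ is immersed, and its only singularities are transverse double points. At most one of these has its gap in $\Pi$.
\item[(c)] A simple solution as in {\rm(b)} with a gap in $\Pi$ is isolated among the simple solutions, at all nearby times, that have the same locally lifted actions and gap.
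\end{itemize}
\end{lemma}

\begin{proof}
Let $k$ range over a separable Banach space $\cH$ of smooth functions vanishing at $t=0,1$, large enough to approximate those with compact support in $(0,1)\times X$. We use a Floer $C_\varepsilon$-space, see \cite[Section 3.2]{MS}. Consider $N$ simple solutions $(u_i,c_i)$ at a common time $t$, with distinct images and with genera $g_i$.

The points at which $u_i$ is an injective immersion and avoids the other curves form an open set of full measure. Indeed, if $c_i=c_j$, then the two curves meet in finitely many points. If $c_i\neq c_j$, then their phases at a common point differ by a nonzero amount less than $\pi$. Their tangent planes there are distinct, and so the intersection has measure zero in each curve.

\emph{Step 1: the universal moduli space is a manifold.} Allow each $u_i$ to be holomorphic for $I_{\vartheta_{t,c_i},\tau_i}$, with an additional unknown $\tau_i\in\R$. This adds no solutions, because $\int u_i^*\omega=0$ forces $\tau_i=0$.

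Consider the linearized Cauchy--Riemann operator, with values in $L^p$ for some $p>2$. Its range is closed. Away from the critical points, its component tangent to the curve can be prescribed freely by varying the complex structure of the domain. Its normal component amounts to a pair of real $2$-forms. For a variation $\xi$ of $u=u_i$, put $a=u^*\iota_\xi\omega$. The first of the two forms is
\[
da-\dot\tau\cdot(\text{a positive area form}).
\]
The second is the variation of $u^*\im(e^{-i\vartheta}\Omega)$.

The $1$-form $a$ can be prescribed arbitrarily away from the critical points, so the first component has dense range. Variations of $k$ do not affect the first component. They change the second by an arbitrary form supported in the open set of full measure found above. Hence the range is dense, and the operator is onto. The universal moduli space is thus a Banach manifold. Its projection to $\cH$ is Fredholm, of index
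\[
1+\sum_i\big((2g_i-2)+2\big)=1+\sum_i2g_i .
\]

\emph{Step 2: jets, actions and gaps vary independently.} Mark finitely many distinct points on the domains. Near each of them, choose a local solution $\xi$ of the linearized equation that realizes a prescribed variation of the value and of the complex derivative of $u$. Near the unmarked critical points, put $\xi=0$.

The form $a$ is closed on these disks. Extend it to a global closed $1$-form with prescribed periods, and with prescribed integrals along paths joining given disjoint pairs of marked points. Extend $\xi$ so that it induces this form. The resulting error in the linearized equation is supported away from the marked and critical points, and its first normal component is zero. We remove its tangential part by varying the domain. We remove its second normal component, up to an arbitrarily small $L^p$ error, by varying $k$ away from the images of the marked points. Finally, we remove what remains with a bounded right inverse. By interior elliptic estimates, this last correction changes the jets and integrals arbitrarily little.

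Consequently the $1$-jets at the marked points and the actions of a basis of loops define a submersion on the universal moduli space. On the locus where the chosen pairs have equal images, their gaps can be added to this submersion.

\emph{Step 3: dimensions.} We apply the Sard--Smale theorem to countably many conditions. Prescribing all the actions of a curve removes $2g_i$ dimensions. A critical point, a triple point or a tangency of two branches removes two more. Prescribing the gap at a double point removes one. A single curve with actions in $\Pi$ therefore moves in dimension one, and (b) and (c) follow.

For (a), fix $t$ and suppose that $\Pi'$ has $r$ generators. The immersed solutions with actions in $\Pi'$ are countable, by Proposition \ref{prop:deform}. Suppose that there are $N$ non-immersed ones. Their actions are integer combinations of the generators. Treat the generators as $r$ real unknowns. For each choice of the integer coefficients, the resulting moduli space has dimension $1+r-2N$. Hence $N\leq(r+1)/2$.
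\end{proof}

At time $1$ the function $k$ vanishes, and we vary the K\"ahler potential instead. For $\omega_\varphi=\omega+dd^c\varphi$, define the action of a loop by adding $\oint d^c\varphi$. The Moser isotopy then preserves actions, so it does not change $\Pi$. For small $\varphi$, it also keeps the phase of $L$ in $\W$.

\begin{lemma}\label{lem:endpoint}
There are arbitrarily small $\varphi$ such that, for $\omega_\varphi$, assertions {\rm(a)} and {\rm(b)} of Lemma \ref{lem:generic} hold at $t=1$, and moreover no double point in {\rm(b)} has its gap in $\Pi$.
\end{lemma}

\begin{proof}
We repeat the previous proof, with $\varphi$ in place of $k$ and with $t=1$ fixed. All solutions now have the same constant phase $\phi$, so finitely many of them have only finitely many singular or common points. Away from these points, $u^*d^c\dot\varphi$ is an arbitrary $1$-form, since it records the normal derivative of $\dot\varphi$ along a Lagrangian.

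The two normal components of the linearization are
\[
d(a+u^*d^c\dot\varphi)-\dot\tau\cdot(\text{positive}),\qquad da'-\dot c\cdot(\text{positive}),
\]
where $a'=u^*\iota_\xi\im(e^{-i\phi}\Omega)$. Like $a$, the form $a'$ determines the normal part of $\xi$ and can be prescribed freely. For Step 1, we use $(\xi,\dot c)$ to approximate the second component, and then $(\dot\varphi,\dot\tau)$ to approximate the first.

For Step 2, we set $\xi=0$ near the unmarked preimages of the singular and common points, and we extend the local solutions so that $a'$ is closed. We then choose $\dot\varphi$ so that $a+u^*d^c\dot\varphi$ is closed and has the prescribed integrals. In Step 3, every dimension is smaller by one, which gives the lemma.
\end{proof}

\section{A special Lagrangian for every stable Lagrangian}\label{sec:proof}

Fix $k$ as in Lemma \ref{lem:generic}. When proving the last assertion of Theorem \ref{thm:main}, we first replace $\omega$ by a form $\omega_\varphi$ as in Lemma \ref{lem:endpoint}.

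\subsection{Admissible paths}

\begin{definition}
An \emph{admissible path} is a continuous family $(L_t)_{t\in[0,T)}$ in $\cS$, where $L_t$ is a solution at time $t$ and $L_0=L$, such that:
\begin{itemize}
\item[-] $L_t$ is nodal for $t$ in a closed discrete subset of $[0,T)$;
\item[-] on the complementary intervals, $L_t$ is embedded and moves smoothly with zero flux.
\end{itemize}
\end{definition}

Along an admissible path, the action of a continuous family of loops is constant. Near a nodal time, the area enclosed by the waist is constant on either side and tends to zero, so it vanishes. It follows that the neighboring $L_t$ are exact near the nodal curve. In particular, all the actions along the path lie in $\Pi$. By Proposition \ref{prop:recognize}, every admissible path satisfies Theorem \ref{thm:main}(i).

\subsection{The limit of an admissible path}
Since $\Pi$ may be dense in $\R$, having actions in $\Pi$ is not a closed condition. This is why we need convergence of the whole path, and not only of a subsequence.

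\begin{prop}\label{prop:limit}
Let $(L_t)_{t<T}$ be an admissible path all of whose limits as $t\to T$ are irreducible. If $T<1$, then $L_t$ converges to an embedded or nodal solution $C$. In the nodal case, $L_t$ is embedded and exact near $C$ for all $t$ close to $T$. If $T=1$ and the conclusion of Lemma \ref{lem:endpoint} holds, then $L_t$ converges to an embedded solution.
\end{prop}

\begin{proof}
\emph{Step 1: the images converge.} Among the images of the limits, choose a curve $C$ whose normalization has maximal genus $g'$. Let $C^\circ$ be the complement in $C$ of small balls around the singular points, chosen so that $C^\circ$ has genus $g'$.

Consider solutions at times near $T$ whose images are close to $C$ in the Hausdorff distance. Any sequence of them that approaches $C$ converges with multiplicity one, because $[C]=[L]$. By positivity of intersections with transverse local foliations, such solutions contain a $C^1$-small graph over $C^\circ$. If one of them is another limit $C'$ of the path, then maximality of $g'$ implies that the loops in this graph generate the first homology of the normalization of $C'$.

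Suppose that the images of the $L_t$ do not converge to $C$. Then, for every small $r>0$, there are intervals $[t_n,t_n']$ tending to $T$ such that $L_{t_n}\to C$, the path stays within distance $r$ of $C$ on $[t_n,t_n']$, and $L_{t_n'}$ is at distance exactly $r$. A subsequence of the $L_{t_n'}$ has a limit $C_r$ at distance $r$ from $C$. The loops in the graph over $C^\circ$ have constant actions during each of these intervals. Hence $C_r$ has the same actions as $C$. We obtain uncountably many simple solutions at time $T$ with actions in one finitely generated group, which contradicts Lemma \ref{lem:generic}(a).

\emph{Step 2: the singularities are nodes.} The path now stays near $C$, so the actions of the normalization of $C$ lie in $\Pi$. By Lemma \ref{lem:generic}(b), $C$ is immersed with $\delta$ transverse double points, and $g=g'+\delta$ by \eqref{eq:adj}.

In a small ball around a double point, an embedded $L_t$ has two boundary circles with linking number one. They lie on the same component of the intersection of $L_t$ with the ball, since otherwise the two components would meet. Thus any stable limit joins the two branches at each double point. These $\delta$ junctions already account for the arithmetic genus $g$, so by stability there are no constant components. Hence $L_t\to C$ in $\cS$, where the domain of $C$ has one node over each double point.

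\emph{Step 3: there is at most one node.} At each node, the area enclosed by the waist of $L_t$ is constant for $t$ near $T$ and tends to zero. It therefore vanishes. The action of a loop passing through the necks is then independent of how it winds around them, and it is constant in $t$. It thus equals the action of the corresponding loop in $C$. So every gap of $C$ lies in $\Pi$.

Lemma \ref{lem:generic}(b) gives $\delta\leq1$, and for $T=1$ Lemma \ref{lem:endpoint} gives $\delta=0$. If $\delta=1$, we have also shown that $L_t$ is exact near $C$. By Lemma \ref{lem:generic}(c), no nodal times accumulate at $T$.
\end{proof}

\subsection{Crossing a node}
We produce the solutions on the other side of a node without gluing. Instead, we pass around the node with a small flux, and then let that flux tend to zero.

\begin{prop}\label{prop:cross}
If an admissible path converges to a nodal solution $C$ at a time $T<1$, then it extends to an admissible path on a longer interval.
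\end{prop}

\begin{proof}
Let $\cN\subset\cS$ be a small closed metric ball around $C$. Its members lie in the neighborhood $U$ of Section \ref{sec:nodes}, and they are embedded or nodal. Lemma \ref{lem:neck} assigns to each embedded member a parameter $\zeta$, which depends continuously on the member up to a small relative error.

Let $\cE\subset\cN$ be the set of members that are exact near $C$. It is closed, because $\lambda$ can be tested on loops of bounded length. By Lemma \ref{lem:generic}(c), we may assume that $C$ is the only nodal member of $\cE$. By Proposition \ref{prop:deform}, the part of $\cE$ at time $T$ is countable. We may therefore choose the radius of $\cN$ so that $\cE\cap\partial\cN$ has no point at time $T$. Choose $\delta>0$ so that it has no point with $|t-T|\leq\delta$. We also require that $[T-\delta,T+\delta]\subset(0,1)$ and that $L_t$ is an embedded member of $\cE$ for $t\in[T-\delta,T)$.

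Fix a class $\eta\in H^1(L_{T-\delta};\R)$ that takes the value $1$ on the waist. It exists because the waist is non-separating. For small $\varepsilon>0$, Proposition \ref{prop:deform} gives a solution at time $T-\delta$ with flux $\varepsilon\eta$, where the waist is oriented so that it encloses area $\varepsilon$. Continue this solution with zero flux, as a path $L_t^\varepsilon$, as long as it lies in $\cN$ and $t\leq T+\delta$. Its waist always encloses area $\varepsilon$, so it cannot approach a nodal solution. By Remark \ref{rmk:extend}, it continues until it reaches $\partial\cN$ or the time $T+\delta$.

We claim that every limit of surfaces $L_t^\varepsilon$, as $\varepsilon\to0$, belongs to $\cE$. The integrals of $\lambda$ over the waist and over the loops outside the neck are $O(\varepsilon)$. It remains to follow one loop through the neck. By the expansion in Lemma \ref{lem:neck}, the isotopy classes of arcs that cross the neck with fixed ends correspond to the lifts of $\arg\zeta$ to $\R$. Since $2\pi\im\zeta+o(|\zeta|)=\varepsilon>0$, a continuous lift of $\arg\zeta$ stays in a bounded interval, independent of $\varepsilon$. The transported loop thus has representatives of uniformly bounded length, and the integral of $\lambda$ over it is $O(\varepsilon)$. This proves the claim.

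It follows that, for small $\varepsilon$, the path $L_t^\varepsilon$ avoids $\partial\cN$ and exists on all of $[T-\delta,T+\delta]$. Along a sequence $\varepsilon\to0$, these paths converge in the Hausdorff sense to a compact connected set $\mathcal{K}\subset\cE$. This set contains $L_{T-\delta}$ and a solution $L_+$ at time $T+\delta$, which is necessarily embedded.

Continue $L_+$ backwards in time with zero flux. The resulting path stays in $\cE\setminus\partial\cN$, and it exists for all $t>T$. Suppose that it does not converge to $C$ as $t$ decreases to $T$. Then it has an embedded limit, so it extends to an arc of embedded solutions over $[T-\delta,T+\delta]$. By Proposition \ref{prop:deform}, this arc is open and closed in $\cE\cap\{|t-T|\leq\delta\}$. It therefore contains $\mathcal{K}$, and in particular $L_{T-\delta}$. By uniqueness it agrees with $(L_t)$ for $t<T$, which is impossible since $L_t\to C$. Hence the backward path converges to $C$, and it provides the required extension.
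\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Admissible paths exist for short times by Proposition \ref{prop:deform}. By Zorn's lemma there is a maximal one, defined on some interval $[0,T)$ with $T\leq1$. As noted above, it satisfies (i).

Suppose that none of its limits at $T$ is decomposable. If $T<1$, then Proposition \ref{prop:limit} shows that it converges to an embedded or a nodal solution. In the first case it extends by Remark \ref{rmk:extend}, and in the second by Proposition \ref{prop:cross}. Both contradict maximality. Hence $T=1$, and by Lemma \ref{lem:compact} a subsequence converges to an irreducible special Lagrangian with multiplicity one.

A decomposable limit is also a limit of embedded members of the path, so it is excluded if $L$ is stable. Its components are $I_\vartheta$-curves with phase in $\W$. Their classes satisfy the three conditions of Definition \ref{def:stable}, by \eqref{eq:adj}. So it is also excluded if $L$ is numerically stable. This proves (ii).

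If the special Lagrangian limit is embedded, then the path extends smoothly to $t=1$ by Remark \ref{rmk:extend}. The nodal times then lie in a compact interval, so there are finitely many. If $L$ is a sphere, then \eqref{eq:adj} gives $-2=2g'-2+2\delta(C)$ for every irreducible limit $C$. Thus $C$ is embedded. For general $L$ and for the form $\omega_\varphi$, the limit is embedded by Proposition \ref{prop:limit}. This proves (iii).\hfill$\Box$

\subsection{Proof of Corollary \ref{cor:main}}
A sphere has no non-separating curves, so no nodal time occurs, and (i) follows from Theorem \ref{thm:main}.

Numerical stability is a cohomological condition, so it is unaffected by a change of K\"ahler potential. This gives the main assertion of (ii). If $[L]$ generates the kernel of $\omega$, then every class $A$ in Definition \ref{def:stable} is a positive multiple of $[L]$, because a window cannot contain both $\phi$ and $\phi\pm\pi$. Hence $L$ is numerically stable. Finally, just before the first nodal time, the waist bounds a disk of area zero and is nonzero in $H_1(L;\Z)$. If there is no such relative class, then there is no nodal time.\hfill$\Box$

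\subsection{Proof of Corollary \ref{cor:free}}
For (i), take $k=0$ and continue $L$ with zero flux on a maximal interval $[0,T)$ of embedded solutions. Let $u$ be a limit at $T$. Since $X$ is aspherical, there are no nonconstant rational curves, so the domain of $u$ is a smooth torus. The map $u$ is an unbranched cover, of some degree $m$, of a simple curve $C$ of genus one. This curve is embedded, by \eqref{eq:adj}.

Pullback is an isomorphism on $H^1(\,\cdot\,;\R)$. Applying Proposition \ref{prop:deform} to both $u$ and $C$, we see that every solution near $u$ is an $m$-fold cover of a deformation of $C$. The $L_t$ are embedded, so $m=1$. By Remark \ref{rmk:extend}, the path reaches $t=1$. Its endpoint is an elliptic curve for a translation-invariant complex structure, and thus an affine subtorus.

For (ii), let $L$ and $L'$ be the two spheres. Their common class $A$ is primitive, since $A\cdot A=-2$. Choose a closed form $\omega'$, $C^\infty$-close to $\omega$, whose kernel on $H_2(X;\Z)$ is exactly $\Z A$. The triple $(\omega',\re\Omega,\im\Omega)$ is definite. By Moser's argument in Weinstein neighborhoods, both spheres have small perturbations that are Lagrangian for $\omega'$, almost calibrated and numerically stable.

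The proof of Corollary \ref{cor:main}(i) uses only definiteness. So each perturbed sphere is isotopic to a sphere that is holomorphic for the structure $I_\phi$ of the new triple, where $\phi=\arg\int_A\Omega$. These two holomorphic spheres coincide, because $A\cdot A<0$.\hfill$\Box$

\subsection{The cotangent bundle: proof of Theorem \ref{thm:nearby}}
Put $\omega=\re\varpi$ and $\Omega=\kappa+i\im\varpi$. This is a definite triple on $T^*\Sigma$, and $I_0$ is the complex structure of $K$. It extends to $\overline{X}=\mathbb{P}(K\oplus\C)$. Let $\Sigma_\infty\subset\overline{X}$ be the section at infinity and $F$ the class of a fiber. Write $s=\tan\gamma$ with $|\gamma|<\pi/2$, and let $\W=(\gamma-\pi/2,\gamma+\pi/2)$, which contains $0$.

Orient $L$ so that its phase lies in $\W$. The projection $L\to\Sigma$ is a homotopy equivalence \cite{Ab,Kr}. Since $\re(e^{-i\gamma}\Omega)$ is positive on $L$ and $\varpi$ is exact, $[L]=[\Sigma]$.

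\emph{The equation.} Choose an increasing diffeomorphism $\Phi:\R\to\W$ with $\Phi(0)=0$. Choose a compactly supported function $h$ such that $\Phi(h)$ restricts to the phase of $L$, and a compactly supported function $\chi\geq0$ equal to $1$ on $L\cup\Sigma$. Put
\[
\vartheta_{t,c}=\Phi\big(\chi\cdot((1-t)h+c)\big).
\]
The structures $I_{\vartheta_{t,c}}$ equal $I_0$ outside the support of $\chi$, so they extend to $\overline{X}$.

Every solution in $T^*\Sigma$ meets the zero section, because $[\Sigma]\cdot[\Sigma]\neq0$. Hence Proposition \ref{prop:deform} applies to it. Moreover $|c|\leq(1-t)\max|h|$, since otherwise $\im\Omega$ would have one sign on the solution and a nonzero integral. The closed form $\re(e^{-i\gamma}\Omega)$ equals $\cos\gamma\cdot\kappa$ on complex lines outside the support of $\chi$. As in Lemma \ref{lem:compact}, it bounds the areas of solutions, measured in a metric on $\overline{X}$.

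\emph{The limits.} Continue $L$ through embedded exact solutions in $T^*\Sigma$. Let $L_n$ be a sequence of them that converges to a stable map in $\overline{X}$. Each $L_n\to\Sigma$ is a homotopy equivalence, so only contractible circles can be pinched. The limit therefore consists of one component of genus $g$, with trees of spheres attached.

A nonconstant sphere has class a multiple of $F$. If it missed $\Sigma_\infty$, it would be null-homologous in $T^*\Sigma$, which contradicts the positivity of $\re(e^{-i\gamma}\Omega)$ on it. So that multiple is positive. The main component thus has class $[\Sigma]-mF$ with $m\geq0$, and its intersection number with $\Sigma_\infty$ is $-m$. If $m=0$, then there are no spheres, and the limit is a simple curve in $T^*\Sigma$. It is embedded by \eqref{eq:adj}.

Suppose that $m>0$. Then the main component is $\Sigma_\infty$. For $r>0$, let $\Sigma_r$ be the complement in $\Sigma$ of the disks of radius $r$ around the attaching points of the trees. For large $n$, part of $L_n$ is the graph of a holomorphic $1$-form $\eta_n$ over $\Sigma_r$. The rest of $L_n$ is a union of disks. Fix a small $r$ and put $M_n=\sup_{\Sigma_r}|\eta_n|$, so that $M_n\to\infty$.

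Each of these disks lifts to the cotangent bundle of the universal cover of $\Sigma$, over a bounded region independent of $n$. Trivialize $K$ over that region. The fiber coordinate is holomorphic on the disk wherever its modulus exceeds a fixed constant. By the maximum principle, it is $O(M_n)$ on the whole disk. Hence $\eta_n/M_n$ is bounded on every $\Sigma_{r'}$, for large $n$, by a constant independent of $r'$.

A subsequence of $\eta_n/M_n$ therefore converges to a nonzero bounded holomorphic $1$-form on the punctured surface, which extends to $\Sigma$. The real part of this form has zero periods, because the $L_n$ are exact. A holomorphic $1$-form on a closed Riemann surface with this property vanishes. This contradiction shows that $m=0$.

\emph{Conclusion.} All limits are embedded curves in $T^*\Sigma$. By Remark \ref{rmk:extend}, the exact isotopy continues to $t=1$, where $c=0$. Its endpoint is a holomorphic curve in $K$ of degree one over $\Sigma$, so it is the graph of a holomorphic $1$-form. That form has exact real part, and so the endpoint is the zero section.\hfill$\Box$

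\end{document}
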